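\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\newcommand{\dimA}{\dim_{\mathrm A}}

\title{On tangent fields and the size of slices}
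\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a slicing theorem which applies to every set and to all of its smooth
slices at once. For any $K\subset\R^d$ one can attach countably many $k$-planes
to each point, in a Borel way, so that every $C^1$ submanifold of codimension
$k$ meets $K$ transversally to these planes in a set of Hausdorff dimension at
most $\max\{0,\dimA K-k\}$. We also find the optimal bound in terms of the
Hausdorff and Assouad dimensions together. The proof rests on a new uniformity
property of microsets: the dyadic tree of any set carries a measure whose
tangent distributions are CP-distributions along every branch, with no
exceptional set.
\end{abstract}
\maketitle

\section{Introduction}
A smooth $s$-dimensional manifold meets a manifold of codimension $k$ in
dimension at most $\max\{0,s-k\}$, except where their tangent planes fail to be
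transverse. For irregular sets, the usual substitute is the slicing theorem
going back to Marstrand \cite{Mar}, which gives this bound for almost every
member of a family of parallel planes. It says nothing about a given slice.

Furstenberg \cite{F70} began the dynamical study of magnification in order to
understand individual slices. His conjecture on slices of products of
$\times p$- and $\times q$-invariant sets was proved by Shmerkin \cite{Shm} and
Wu \cite{Wu19}; see \cite{Aus} for another proof and \cite{SU} for recent
progress on self-similar sets. These results depend on invariance. For general
planar sets, D\k{a}browski, Orponen and Wang \cite{DOW} estimate how much is
covered by the overly large slices in a typical direction.

A general compact set $K$ still has \emph{microsets}, the limits of its magnified
pieces. Their largest Hausdorff dimension is the \emph{Assouad dimension}
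$\dimA K$ \cite{F08,KOR}. For any set $K$, this is the infimum of those $s$ for
which $K\cap B(x,R)$ can be covered by $O((R/r)^s)$ balls of radius $r$,
uniformly in $x$ and $0<r\le R<1$. Passing to microsets gives strong projection
theorems. Orponen \cite{Orp} proved that the exceptional set below has
dimension zero, and Wu improved this as follows.
\begin{proposition}[\cite{Wu25}]\label{p:wu}
Let $K\subset\R^2$ be non-empty. Then $\dimA\pi(K)\ge\min\{1,\dimA K\}$ for all
but countably many orthogonal projections $\pi$ onto lines.
\end{proposition}
Motivated by Orponen's theorem, Balka, Orgov\'anyi and Rutar \cite{BOR} ask how
much regularity can be gained by passing to microsets. They show that one
cannot hope for Ahlfors--David regular subsets of positive dimension. What is
always available is statistical regularity at almost every point of a measure
\cite{F08,H10,HS}. This suffices for projections, but a slice is usually a null
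set.

We show that statistical regularity can be arranged at \emph{every} point. As a
result, every set has a substitute for a tangent plane which governs all of its
smooth slices.

\subsection{Tangent fields and slices}
Throughout, $1\le k<d$ are integers and $G(d,k)$ is the space of
$k$-dimensional linear subspaces of $\R^d$. A \emph{countable field of
$k$-planes} is a sequence $\tau=(\tau_n)$ of Borel maps $\R^d\to G(d,k)$. For
$V\in G(d,d-k)$ we write
\[
 V\pitchfork\tau(x)\quad\text{if}\quad V\cap\tau_n(x)=\{0\}\text{ for all }n.
\]
This condition is generic. By Fubini's theorem, for any finite Borel measure
$\lambda$, almost every $V$ satisfies it at $\lambda$-almost every $x$. Set
\[
 \gamma_k(K)=\Bigl(1-\frac{k}{\max\{k,\dimA K\}}\Bigr)\dimH K
 \le\max\{0,\dimA K-k\}.
\]
Our main result is the following.
\begin{itheorem}\label{it:field}
For every non-empty set $K\subset\R^d$ there is a countable field of $k$-planes
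$\tau$ with the following properties.
\begin{enumerate}
\item Every $C^1$ submanifold $M\subset\R^d$ of codimension $k$ satisfies
\[
 \dimH\{x\in K\cap M:T_xM\pitchfork\tau(x)\}\le\gamma_k(K).
\]
\item More generally, let $E\subset K$ be arbitrary and let $f$ map a
neighbourhood of $E$ to $\R^k$. Suppose that at each $x\in E$ the derivative
$D_xf$ exists, has rank $k$, and satisfies $\ker D_xf\pitchfork\tau(x)$. Then
\[
 \dimH E\le\dimP f(E)+\gamma_k(K).
\]
\end{enumerate}
\end{itheorem}
Here $\dimP$ is the packing dimension. The field is chosen once, before $M$, $E$
and $f$. If $K$ is Ahlfors--David $s$-regular, then $\gamma_k(K)=\max\{0,s-k\}$,
exactly as for a manifold.

The bound $\gamma_k(K)$ is optimal for all values of $\dimH K$ and $\dimA K$.
Moreover, the field must be allowed to depend on the point, and finitely many
planes do not suffice. We prove these claims in \S\ref{ss:sharp}. There we also
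recover Proposition~\ref{p:wu} by applying (ii) to sets of full measure in a
microset.

Taking $K=A\times B$ and $f(x,y)=y-g(x)$, we find that \emph{any} two sets obey
Furstenberg's intersection bound, in terms of their Assouad dimensions, up to
countably many resonant slopes at each pair of points.
\begin{corollary}
For all non-empty $A,B\subset\R$ there are Borel functions
$r_n\colon\R^2\to\R$, $n\in\N$, such that every differentiable
$g\colon\R\to\R$ satisfies
\[
 \dimH\{x\in A\cap g^{-1}(B):g'(x)\ne r_n(x,g(x))\text{ for all }n\}
 \le\max\{0,\dimA A+\dimA B-1\}.
\]
\end{corollary}
Our proof does not identify the slopes $r_n$, so the corollary does not contain
the theorem of Shmerkin and Wu.

The closest predecessor of Theorem~\ref{it:field} in form is the theorem of
Alberti, Cs\"ornyei and Preiss \cite{ACP}: a planar null set has a line field
to which every rectifiable curve is tangent at almost every point of the
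intersection, with respect to length. David, Eriksson-Bique and Schul
\cite{DES} construct such fields for doubling subsets of Hilbert space, with
dimension bounded by the Assouad dimension. These results put no restriction on
intersections of zero length. If we disregard the Assouad dimension, then one
plane per point suffices in our setting too.
\begin{itheorem}\label{it:single}
For every non-empty set $K\subset\R^d$ there is a Borel map
$\tau\colon\R^d\to G(d,k)$ such that every $C^1$ submanifold $M$ of codimension
$k$ satisfies
\[
 \dimH\{x\in K\cap M:T_xM\cap\tau(x)=\{0\}\}\le\frac{d-k}{d}\dimH K.
\]
\end{itheorem}
This bound is also optimal. In the plane, the factor $1/2$ corresponds to the
covering of $N$ points by $O(\sqrt N)$ Lipschitz graphs which underlies
\cite{ACP}.

\subsection{Uniformity of microsets at every point}
The \emph{tangent distributions} of a measure at a point record the statistics
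of its successive magnifications there. At almost every point they are
\emph{CP-distributions}: they are stationary, and the point looks like a random
sample from the magnified measure \cite{H10,HS}. The definitions are in
\S\ref{ss:cp}. This can fail at individual points even for Lebesgue measure,
for instance at points which are not normal in base $2$. For a well-chosen
measure it never fails.
\begin{itheorem}\label{it:neutral}
The dyadic tree of any non-empty set $K\subset[0,1)^d$ carries a fully
supported probability measure all of whose tangent distributions, along every
branch, are CP-distributions.
\end{itheorem}
We prove this in \S\ref{s:neutral}. The fixed point argument is Levin's
construction of a \emph{neutral measure} in algorithmic randomness \cite{Lev};
see also \cite{DM}.

In \S\ref{s:slices} we show that the tangent distributions of this one measure
control all slices of $K$. This step draws on the local entropy averages of
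Hochman and Shmerkin \cite{HS}, and is related in spirit to \cite{Aus} and to
the point-to-set principle \cite{LL}. In \S\ref{s:exceptional} we describe the
exceptional projections of a CP-distribution. For ergodic distributions in the
plane this is due to Wu \cite{Wu25}, and we use his idea that perturbing an
exceptional direction increases the dimension of the projection. We need all
dimensions and non-ergodic distributions, so we give a complete proof.
Theorems~\ref{it:field} and~\ref{it:single} are deduced in \S\ref{s:fields}.

\section{Measures for which every point is typical}\label{s:neutral}
This section contains the proof of Theorem~\ref{it:neutral}. Logarithms are in
base $2$, and $\cP(\cdot)$ denotes the Borel probability measures with the
weak-$*$ topology.

\subsection{Dyadic trees and CP-distributions}\label{ss:cp}
Let $\Lambda=\{0,1\}^d$ and $\Omega=\Lambda^{\N}$, with shift $\sigma$. We write
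$\omega|n$ for the first $n$ letters of $\omega$ and $[w]$ for the cylinder of a
word $w$. Put
\[
 X(\omega)=\sum_{n\ge1}\omega_n2^{-n},\qquad X_w=\sum_{n\le|w|}w_n2^{-n}.
\]
Each $x\in[0,1)^d$ has a unique code $\omega(x)$ such that
$x\in X_{\omega(x)|n}+[0,2^{-n})^d$ for all $n$. The set of branches of the
dyadic tree of $K\subset[0,1)^d$ is the closure of $\omega(K)$.

For $\nu\in\cP(\Omega)$ with $\nu[w]>0$, let $\nu^w(E)=\nu(wE)/\nu[w]$. The
magnification map
\[
 \Phi(\nu,\omega)=(\nu^{\omega_1},\sigma\omega)
\]
is defined and continuous on the open set where $\nu[\omega_1]>0$.
\begin{definition}
A probability measure $P$ on $\cP(\Omega)\times\Omega$ is \emph{adapted} if the
conditional law of $\omega$ given $\nu$ is $\nu$. Equivalently,
\begin{equation}\label{e:adapted}
 \int h(\nu)\bigl(1_{[v]}(\omega)-\nu[v]\bigr)\,dP=0
\end{equation}
for all continuous $h$ and all words $v$. It is a \emph{CP-distribution} if it
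is also $\Phi$-invariant. The \emph{tangent distributions} of
$\mu\in\cP(\Omega)$ at a point $\omega$ of its support are the accumulation
points of $N^{-1}\sum_{n<N}\delta_{\Phi^n(\mu,\omega)}$ as $N\to\infty$.
\end{definition}
Condition \eqref{e:adapted} is closed, and $\Phi$ is continuous almost
everywhere for an adapted measure. Hence the set $\CP$ of CP-distributions is
compact, and every adapted tangent distribution belongs to $\CP$. The
\emph{dimension}
\[
 \alpha(P)=\int-\log\nu[\omega_1]\,dP
 =\int-\sum_{a\in\Lambda}\nu[a]\log\nu[a]\,dP
\]
is continuous on $\CP$. If $(\nu,\omega)$ has law $P$, then $\omega|n$ has
conditional entropy $n\alpha(P)$ given $\nu$.

We write $P=\int Q\,d\Xi_P(Q)$ for the ergodic decomposition. Almost every $Q$
is again a CP-distribution \cite{F08}. Indeed, if $\mathcal A$ is invariant and
$\phi(\nu)=P(\mathcal A\mid\nu)$, then $\phi(\nu^{\omega|n})\to1_{\mathcal A}$
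by martingale convergence. Stationarity forces $\phi\in\{0,1\}$, so invariant
sets depend only on $\nu$, and conditioning on them preserves
\eqref{e:adapted}.

\subsection{Constructing the measure}
We prove Theorem~\ref{it:neutral} in a slightly stronger form.
\begin{theorem}\label{t:neutral}
Let $\mu_0\in\cP(\Omega)$ have support $\Sigma$. There is a $\mu\in\cP(\Sigma)$
with $\mu\ge\mu_0/2$ whose tangent distributions at every $\omega\in\Sigma$ are
CP-distributions.
\end{theorem}
\begin{proof}
For $\lambda\in\cP(\Sigma)$ let $\mu_\lambda=(\mu_0+\lambda)/2$. Enumerate as
$(h_i,v_i)$ the pairs in which $v_i$ is a non-empty word and $h_i$ belongs to a
fixed countable dense subset of the unit ball of $C(\cP(\Omega))$. Define
\[
 D_{i,n}(\lambda,\omega)=h_i(\mu_\lambda^{\omega|n})
 \bigl(1_{[v_i]}(\sigma^n\omega)-\mu_\lambda^{\omega|n}[v_i]\bigr).
\]
These functions are bounded by $1$. They are continuous on
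$\cP(\Sigma)\times\Sigma$, since $\mu_\lambda[w]\ge\mu_0[w]/2>0$ whenever $[w]$
meets $\Sigma$.

For fixed $\lambda$, the function $D_{i,n}$ depends only on $\omega|(n+|v_i|)$,
and under $\mu_\lambda$ it has mean zero given $\omega|n$. Thus $D_{i,n}$ and
$D_{i,n'}$ are orthogonal if $|n-n'|\ge|v_i|$, and
$\int(\sum_{n<N}D_{i,n})^2\,d\mu_\lambda\le2|v_i|N$. We can therefore choose
constants $c_i>0$ so that the lower semicontinuous function
\[
 \Psi(\lambda,\omega)=\sum_ic_i\sum_{l\ge1}
 \Bigl(\frac1{l^2}\sum_{n<l^2}D_{i,n}(\lambda,\omega)\Bigr)^2
\]
satisfies $\int\Psi(\lambda,\cdot)\,d\mu_\lambda\le1$ for every $\lambda$. In
particular, $\int\Psi(\lambda,\cdot)\,d\lambda\le2$.

Consider the closed sets $C_\omega=\{\lambda:\Psi(\lambda,\omega)\le2\}$. Every
finitely supported $\lambda$ lies in $C_\omega$ for one of its atoms $\omega$.
The Knaster--Kuratowski--Mazurkiewicz lemma states that closed sets indexed by
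the vertices of a simplex have a common point, provided that each face is
covered by the sets indexed by its vertices. Hence any finitely many $C_\omega$
intersect. By compactness, some $\lambda$ lies in all of them.

Let $\mu=\mu_\lambda$ and $\omega\in\Sigma$. Since $\Psi(\lambda,\omega)$ is
finite, the averages $N^{-1}\sum_{n<N}D_{i,n}(\lambda,\omega)$ tend to $0$ along
the squares, and hence along all $N$. So every tangent distribution at $\omega$
satisfies \eqref{e:adapted}.
\end{proof}

\subsection{Choosing a distribution at each point}
We use the following \emph{selection theorem} \cite[Theorem~18.18]{Kec}. If
$\mathcal X,\mathcal Y$ are non-empty Polish spaces and
$\mathcal R\subset\mathcal X\times\mathcal Y$ is Borel with compact sections
$\mathcal R_x$, then there is a Borel map $\phi\colon\mathcal X\to\mathcal Y$
with $\phi(x)\in\mathcal R_x$ whenever $\mathcal R_x\ne\varnothing$.
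\begin{corollary}\label{c:choice}
Let $\varnothing\ne K\subset[0,1)^d$. There are a measure $\mu\in\cP(\Omega)$
and a Borel map $x\mapsto P_x$ from $[0,1)^d$ to $\CP$ such that for every
$x\in K$:
\begin{enumerate}
\item $P_x$ is a tangent distribution of $\mu$ at $\omega(x)$;
\item $\alpha(P_x)\le\dimH K$;
\item $\alpha(Q)\le\dimA K$ for $\Xi_{P_x}$-almost every $Q$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $t=\dimH K$ and let $\Sigma$ be the closure of $\omega(K)$. For each $j$,
cover $\omega(K)$ by cylinders $[w]$ meeting it, with $|w|\ge j$ and
$\sum_w2^{-|w|(t+1/j)}\le2^{-j}$. Place mass $2^{-|w|(t+1/j)}$ at a point of
$\Sigma\cap[w]$ for each of these cylinders. Add a probability measure with
support $\Sigma$, and normalize to obtain $\mu_0$. Let $\mu$ be given by
Theorem~\ref{t:neutral}.

If $x\in K$ and $\omega=\omega(x)$, then along some sequence of $N\to\infty$,
\[
 \frac1N\sum_{n<N}-\log\mu^{\omega|n}[\omega_{n+1}]
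 =-\frac1N\log\mu[\omega|N]\le t+o(1).
\]
The function $-\log\nu[\omega_1]$ is non-negative and lower semicontinuous, so
some tangent distribution at $\omega$ has dimension at most $t$. The pairs
$(x,P)$ with $\omega(x)\in\Sigma$ which satisfy (i) and (ii) form a Borel set
with compact sections. The selection theorem gives $P_x$.

If $s>\dimA K$, then each $\mu^w$ charges at most $C_s2^{sn}$ cylinders of
length $n$. This property passes to limits, so it holds for $P_x$-almost every
$\nu$. Hence $n\alpha(Q)\le sn+\log C_s$ for all $n$ and almost every $Q$,
which gives (iii).
\end{proof}

\section{From microsets to slices}\label{s:slices}
We now bound the slices of $K$ in terms of the distributions $P_x$.

\subsection{Preliminaries on entropy}
Let $H$ and $I$ denote Shannon entropy and mutual information. For a vector $y$
let $[y]_n=\lfloor2^ny\rfloor$, taken coordinatewise, and for a random vector
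$Y$ let $H_n(Y\mid\cG)=H([Y]_n\mid\cG)$. Unless otherwise stated, implicit
constants depend only on $d$ and on a bound for the norms of the linear maps
involved.

If $y$ is $\cG$-measurable and $\E|Y-y|^2\le v4^{-n}$, comparison with a
Gaussian in $\R^d$ gives
\begin{equation}\label{e:var}
 H_n(Y\mid\cG)\le\tfrac d2\log(1+v)+O(1).
\end{equation}
We often use the consequence that $H_n(Y\mid\cG)$ changes by $O(1)$ when we add
to $Y$ a $\cG$-measurable vector, or any vector of $L^2$-norm $O(2^{-n})$.

By telescoping, $mH_n(Y\mid\cG)\ge\sum_{i=0}^{n-m}H_{i+m}(Y\mid\cG,[Y]_i)$.
Thus, if $\cF_i\supset\cG$ and $H_i(Y\mid\cF_i)=O(1)$ for all $i$, then
\begin{equation}\label{e:average}
 H_n(Y\mid\cG)\ge\frac1m\sum_{i=0}^{n-m}H_{i+m}(Y\mid\cF_i)-O(n/m).
\end{equation}
Finally, we recall the Kaimanovich--Vershik inequality \cite{KV} (see also
\cite{H14}). If $Y,Z_1,\dots,Z_r$ are independent and take finitely many values
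in $\Z^d$, and the $Z_l$ have the same law, then
\begin{equation}\label{e:kv}
 H(Y+Z_1+\dots+Z_r)\le rH(Y+Z_1)-(r-1)H(Y).
\end{equation}

\subsection{Projections of CP-distributions}
Let $(\nu,\omega)$ have law $P\in\CP$ and write $X=X(\omega)$. For a linear map
$\pi$ on $\R^d$, let $h_n(\nu,\pi)$ be the entropy of $[\pi X]_n$ under $\nu$,
and set
\[
 a_n(\pi)=H_n(\pi X\mid\nu)=\int h_n(\nu,\pi)\,dP.
\]
Stationarity gives
\begin{equation}\label{e:stat}
 H_{i+m}(\pi X\mid\nu,\omega|i)=a_m(\pi)+O(1).
\end{equation}
We denote by $\pi_V$ the orthogonal projection with \emph{kernel} $V$.
\begin{lemma}\label{l:beta}
The limit $\lim_na_n(\pi)/n$ exists and depends only on $P$ and $V=\ker\pi$.
Denote it by $\beta_P(V)$, or simply $\beta(V)$.
\begin{enumerate}
\item The map $(P,V)\mapsto\beta_P(V)$ is lower semicontinuous, and
$\beta_P(V)=\int\beta_Q(V)\,d\Xi_P(Q)$.
\item We have $\beta(\{0\})=\alpha(P)$ and $\beta(\R^d)=0$. If $V\subset W$,
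then $0\le\beta(V)-\beta(W)\le\dim W-\dim V$.
\item We have $\beta(V\cap W)+\beta(V+W)\le\beta(V)+\beta(W)$.
\item Suppose $P$ is ergodic. If $\mathcal V$ is a compact family of subspaces,
then almost surely
\[
 \liminf_{n\to\infty}\inf_{V\in\mathcal V}h_n(\nu,\pi_V)/n
 \ge\min_{V\in\mathcal V}\beta(V).
\]
For each $V$, we have $h_n(\nu,\pi_V)/n\to\beta(V)$ in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\omega|i$ leaves $O(1)$ possibilities for $[\pi X]_i$, \eqref{e:stat}
implies $a_{i+m}\ge a_i+a_m-O(1)$. So the limit exists and is at least
$(a_m-O(1))/m$ for every $m$. Two maps with the same kernel are linear
functions of each other, so they have the same limit.

If $\|\pi-\pi_0\|\le2^{-m}$, then $h_m(\nu,\pi)$ is within $O(1)$ of the
entropy of $[\pi_0X_{\omega|m}]_m$ under $\nu$, which is continuous in $\nu$.
Together with the preceding bound, this gives lower semicontinuity. The
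integral formula follows from bounded convergence. Part (ii) follows from the
chain rule. Part (iii) is submodularity of entropy: $(\pi_V,\pi_W)$ has kernel
$V\cap W$, and $\pi_{V+W}$ factors through both $\pi_V$ and $\pi_W$.

For (iv), apply \eqref{e:average} to a fixed $\nu$. Uniformly in
$\|\pi-\pi_0\|\le2^{-m}$,
\[
 \frac{h_n(\nu,\pi)}n\ge\frac1{mn}\sum_{i=0}^{n-m}
 \int h_m(\nu^{\omega|i},\pi_0)\,d\nu(\omega)-O(1/m).
\]
By the ergodic theorem, the main term tends almost surely to $a_m(\pi_0)/m$.
Choosing $m$ large for each $\pi_0$ and taking a finite subcover of
$\mathcal V$ proves the first claim. The second follows because
$h_n(\nu,\pi_V)/n$ is bounded and its mean tends to $\beta(V)$.
\end{proof}
The dimension lost along $V$ is
\[
 \Delta_P(V)=\alpha(P)-\beta_P(V).
\]
It is upper semicontinuous in $(P,V)$.

\subsection{Counting cubes in a slice}
In the next statement the set $E$ may well be null for $\mu$. This is where we
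need Theorem~\ref{it:neutral} to hold at every point.
\begin{proposition}\label{p:slice}
Let $K$, $\mu$ and $P_x$ be as in Corollary~\ref{c:choice}. Let
$\varnothing\ne E\subset K$, and let $f$ be an $\R^k$-valued map which is
differentiable at each point of $E$. Then
\[
 \dimH E\le\dimP f(E)+\sup_{x\in E}\Delta_{P_x}(\ker D_xf).
\]
\end{proposition}
\begin{proof}
Fix $b>\dimP f(E)$ and a number $t$ larger than the supremum.

We first define a test function. Given $m\in\N$ and an orthogonal projection
$\pi$, write $w\sim w'$ for $w,w'\in\Lambda^m$ if
$|\pi X_w-\pi X_{w'}|\le3d\,2^{-m}$. Set
\[
 q_\nu(w)=\frac{\nu[w]+4^{-dm}}{\sum_{w'\sim w}(\nu[w']+4^{-dm})},
 \qquad g(\nu,\omega)=-\log q_\nu(\omega|m).
\]
Then $g$ is continuous, and
\begin{equation}\label{e:kraft}
 \sum_{w\in\mathcal A}q_\nu(w)\le1
 \quad\text{if }w\sim w'\text{ for all }w,w'\in\mathcal A.
\end{equation}
We claim that for every $P\in\CP$,
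\begin{equation}\label{e:test}
 \int g\,dP\le m\alpha(P)-a_m(\pi)+O(1).
\end{equation}
Fix $\nu$, let $p_z=\nu\{\omega:[\pi X_{\omega|m}]_m=z\}$, and let $p_z^*$ be
the sum of $p_{z'}$ over $|z'-z|\le4d$. If $[\pi X_w]_m=z$, the denominator of
$q_\nu(w)$ is at most $p_z^*+2^{-dm}$. At most $2^{dm}$ of the $p_z$ are
positive, so Jensen's inequality gives
\[
 \sum_{p_z>0}p_z\log\frac{p_z^*+2^{-dm}}{p_z}
 \le\log\Bigl(1+\sum_zp_z^*\Bigr)=O(1).
\]
Thus $\int g(\nu,\cdot)\,d\nu\le-\sum_w\nu[w]\log\nu[w]-h_m(\nu,\pi)+O(1)$.
Since $P$ is adapted, \eqref{e:test} follows by integration.

Next we split $E$ into countably many pieces. Let $x\in E$ and $V=\ker D_xf$.
Take $m$ large, and take $\pi$ from a fixed countable dense set of orthogonal
projections with $\|\pi-\pi_V\|\le2^{-m-1}$. By \eqref{e:test},
\begin{equation}\label{e:cheap}
 \int g\,dP_x<tm.
\end{equation}
Since $\pi_V$ factors through $D_xf$, there is an $R\in\N$ such that
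\begin{equation}\label{e:flat}
 |\pi(y-x)|\le R|f(y)-f(x)|+2^{-m}|y-x|
\end{equation}
for all $y\in E$ with $|y-x|<1/R$. There are countably many triples
$(m,\pi,R)$, and $f(E)$ is a countable union of sets of upper box dimension less
than $b$. We may therefore assume that one triple satisfies \eqref{e:cheap} and
\eqref{e:flat} for all $x,y\in E$, and that for each $N$ the set $f(E)$ is
covered by $O_E(2^{bN})$ sets of diameter at most $2^{-N}/R$.

Let $N\ge2m$, fix one such set $J$, and let
$\mathcal T=\{\omega(x)|N:x\in E\cap f^{-1}(J)\}$. Suppose that the codes of
$x,y\in E\cap f^{-1}(J)$ agree in their first $n\le N-m$ letters. By
\eqref{e:flat}, $|\pi(y-x)|\le(1+\sqrt d)2^{-n-m}$, so their next blocks of $m$
letters are related by $\sim$. For $0\le r<m$, applying \eqref{e:kraft} block
by block gives
\[
 \sum_{w\in\mathcal T}\ \prod_{\substack{0\le n\le N-m\\n\equiv r\bmod m}}
 q_{\mu^{w|n}}(w_{n+1}\cdots w_{n+m})\le4^{dm}.
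\]
The factor $4^{dm}$ accounts for the incomplete blocks at the two ends. Put
\[
 G_N(w)=-\sum_{n=0}^{N-m}\log q_{\mu^{w|n}}(w_{n+1}\cdots w_{n+m}).
\]
Averaging over $r$ and using the inequality of arithmetic and geometric means,
we obtain $\sum_{w\in\mathcal T}2^{-G_N(w)/m}\le4^{dm}$. So at most
$4^{dm}2^{tN}$ words $w\in\mathcal T$ have $G_N(w)\le tmN$.

Summing over $J$, the set $E_N=\{x\in E:G_N(\omega(x)|N)\le tmN\}$ is covered
by $O_{E,m}(2^{(b+t)N})$ cubes of side $2^{-N}$. On the other hand,
$G_N(\omega|N)=\sum_{n=0}^{N-m}g(\Phi^n(\mu,\omega))$. Since $P_x$ is a tangent
distribution at $\omega(x)$, \eqref{e:cheap} shows that each $x\in E$ lies in
infinitely many $E_N$. Hence $\dimH E\le b+t$.
\end{proof}

\section{Exceptional subspaces of a CP-distribution}\label{s:exceptional}
We now show that $\Delta_P(V)$ is as small as possible whenever $V$ is
transverse to a suitable countable family of planes.

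\subsection{Growth under convolution}
The first lemma is a variant of Hochman's inverse theorem \cite{H14,H15}. The
proof follows his method, which combines \eqref{e:kv} with the central limit
theorem.
\begin{lemma}\label{l:growth}
Let $P\in\CP$ be ergodic and let $V\subset W\ne\R^d$. Suppose that
$\beta(W+\R e)>\beta(W)-1$ for all unit vectors $e\in W^\perp$. For every $c>0$
there is a $\delta>0$ such that the following holds for every $C_0$ and all
sufficiently large $n$.

Let $(\nu,\omega)$ have law $P$, and let $\cG$ be a $\sigma$-algebra for which
$\nu$ is measurable. Let $Z\in W^\perp$ be a random vector with
$|Z|\le\sqrt d$ which is conditionally independent of $\omega$ given $\cG$. If
$I(\omega;\cG\mid\nu)\le C_0$ and $H_n(Z\mid\cG)\ge cn$, then
\[
 H_n(\pi_VX+Z\mid\cG)\ge(\beta(V)+\delta)n.
\]
\end{lemma}
\begin{proof}
Write $\pi=\pi_V$, $\rho=\pi_W$, $\rho_e=\pi_{W+\R e}$ and $b=\beta(V)$. In this
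proof implicit constants may depend on $c$. We choose $\eps$ small and then
$m$, $p$, $n$ large, in this order.

\emph{Step 1: $Z$ has positive variance at many scales.}
Let $v_l=4^l\E|Z-\E(Z\mid\cG,[Z]_l)|^2$, so $v_l\le d$. By \eqref{e:var},
\[
 H_{l+q}(Z\mid\cG,[Z]_l)\le\tfrac d2\log(1+4^qv_l)+O(1).
\]
The sum of the left side over $0\le l<n$ is at least $qcn-O(q^2)$. Fix
$q=q(c,d)$ large and apply Jensen's inequality. We obtain $c_1=c_1(c,d)>0$ such
that, for large $n$,
\begin{equation}\label{e:variance}
 \frac1n\sum_{l<n}v_l\ge3c_1.
\end{equation}

\emph{Step 2: most magnifications have room to grow.}
By lower semicontinuity and compactness, there is a $\kappa\in(0,1)$ with
$\beta(W+\R e)>\beta(W)-1+2\kappa$ for all unit $e\in W^\perp$. By
Lemma~\ref{l:beta}(iv), for large $m$ the measure $\eta=\nu$ satisfies
\begin{equation}\label{e:good}
 \begin{aligned}
 h_m(\eta,\pi)&\ge(b-\eps)m-O(1),\\
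 m+h_m(\eta,\rho_e)-h_m(\eta,\rho)&\ge\kappa m-O(1)\quad\text{for all such }e
 \end{aligned}
\end{equation}
with probability at least $1-\eps$. By stationarity, so does $\nu^{\omega|i}$.

Let $\nu_i$ be the conditional law of $\sigma^i\omega$ given
$(\cG,\omega|i)$. The chain rule gives
\[
 \sum_{i\ge0}I(\omega_{i+1}\cdots\omega_{i+m};\cG\mid\nu,\omega|i)\le mC_0.
\]
Choose $i$ uniformly from $\{0,\dots,n-m\}$. By Pinsker's inequality, the
expected total variation distance between the marginals of $\nu_i$ and
$\nu^{\omega|i}$ on $\Lambda^m$ tends to $0$ as $n\to\infty$. Up to $O(1)$, each
entropy in \eqref{e:good} is the entropy of a function on the finite set
$\Lambda^m$. So, for large $n$ and with a larger constant, $\eta=\nu_i$
satisfies \eqref{e:good} with probability at least $1-2\eps$.

\emph{Step 3: adding many copies of $Z$.}
Let $r=4^p$. Take copies $Z_1,\dots,Z_r$ of $Z$ which, given $\cG$, are
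independent of each other and of $\omega$. Let $S=Z_1+\dots+Z_r$, and let
$\cF_i$ be generated by $\cG$, $\omega|i$ and all the $[Z_l]_{i+p}$.

Conditionally on $\cF_i$, the vector $2^i(\pi X+S)$ is a translate of
$Y+\Gamma$, where $Y=\pi X(\sigma^i\omega)$ and
$\Gamma=2^i(S-\E(S\mid\cF_i))$ are independent, and $\sigma^i\omega$ has law
$\nu_i$. The vector $\Gamma\in W^\perp$ is a sum of $r$ independent centred
vectors of length at most $\sqrt d\,2^{-p}$. Its conditional variance
$v=\E(|\Gamma|^2\mid\cF_i)$ is at most $d$ and has mean $v_{i+p}$. In
particular, $H_i(\pi X+S\mid\cF_i)=O(1)$. By \eqref{e:variance}, for random $i$
we have $v\ge c_1$ with probability at least $c_2=c_1/d$.

Fix $i$ and the conditioning. We always have $H_m(Y+\Gamma)\ge H_m(Y)-O(1)$.
Suppose now that $v\ge c_1$ and that $\nu_i$ satisfies \eqref{e:good}. If $p$
is large in terms of $m$ and $d$, then $\Gamma$ can be coupled to a centred
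Gaussian $G$ with the same covariance so that $\E|\Gamma-G|^2\le4^{-m}$.
Indeed, along any sequence of such sums with $p\to\infty$ and convergent
covariances, Lindeberg's theorem gives convergence in law, and the second
moments converge. We take $(\Gamma,G)$ independent of $Y$.

Write $G=\xi e+G'$, where $e\in W^\perp$ is a unit eigenvector for the largest
eigenvalue of the covariance and $G'\perp e$. Then $\xi$ is independent of $G'$
and has variance at least $c_1/d$. Two applications of the chain rule give
\begin{align*}
 H_m(Y+G)&\ge H_m(\rho Y+G)+H_m(Y+G\mid G,[\rho Y]_m)-O(1)\\
 &\ge H_m(\rho Y+G)+H_m(Y)-H_m(\rho Y)-O(1),\\
 H_m(\rho Y+G)&\ge H_m(\rho_eY+G')+H_m(\rho Y+G\mid Y,G')-O(1)\\
 &\ge H_m(\rho_eY)+m-O(1).
\end{align*}
Since $\rho\pi=\rho$ and $\rho_e\pi=\rho_e$, \eqref{e:good} yields
$H_m(Y+\Gamma)\ge H_m(Y)+\kappa m-O(1)$.

This gain occurs with probability at least $c_2-2\eps$. By \eqref{e:average},
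\[
 H_n(\pi X+S\mid\cG)\ge\bigl(b+c_2\kappa-O(\eps)-O(1/m)\bigr)n
 \ge(b+c_2\kappa/2)n.
\]
Also $H_n(\pi X\mid\cG)\ge a_n(\pi)-C_0=bn-o(n)$. Apply \eqref{e:kv} to
$[\pi X]_n$ and the $[Z_l]_n$, conditionally on $\cG$. Rounding costs $O_r(1)$,
so the lemma holds with $\delta=c_2\kappa/(3r)$.
\end{proof}

\subsection{Perturbing a subspace}
\begin{proposition}\label{p:perturb}
Let $P\in\CP$ be ergodic and let $V$ be a subspace. Let $W\supset V$ be maximal
subject to
\begin{equation}\label{e:sat}
 \beta(V)=\beta(W)+\dim W-\dim V.
\end{equation}
If $V_j\to V$ and $\beta(V_j)\to\beta(V)$, then $\beta(V_j\cap W)\to\beta(V)$.
\end{proposition}
\begin{proof}
We may assume $W\ne\R^d$. Write $b=\beta(V)$, $\pi=\pi_V$ and $\rho=\pi_W$.
Since $\beta(V_j\cap W)\ge\beta(V_j)$, if the conclusion fails we may assume
that $\beta(V_j\cap W)\ge b+3c$ for some $c>0$ and all $j$. By maximality of
$W$, Lemma~\ref{l:growth} applies and gives $\delta>0$. We choose the following
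parameters large, in order: $n$, a multiple $N$ of $n$, the index $j$, and a
multiple $L$ of $N$.

Let $\pi_j$ be the projection onto $V^\perp$ along $V_j$. For large $j$ we have
$\|\pi_j-\pi\|\le2^{-N}$. Decompose
\[
 \pi_j=U+2^{-N}T,\qquad T=2^N\rho(\pi_j-\pi).
\]
Then $\|T\|\le1$, $\|U-\pi\|\le2^{-N}$ and $\rho U=\rho$. Hence
$\ker U\subset W$ and $\ker U\cap\ker T=V_j\cap W$. Since $U$ takes values in
$V^\perp$, we have $\dim\ker U\ge\dim V$. By Lemma~\ref{l:beta}(ii) and
\eqref{e:sat},
\begin{equation}\label{e:U}
 \beta(\ker U)\le b.
\end{equation}
Put $Y=UX$ and $Z=TX$. For $i\in\{0,n,\dots,L-n\}$, let $\cG_i$ be generated
by $\nu$, $[Y]_{i+N}$ and $[Z]_i$, and set
\[
 A_i=[Y]_{i+N+n},\qquad B_i=[Z]_{i+n}.
\]
Given $\cG_i$, each of $A_i$ and $B_i$ takes at most $2^{dn}$ values, and
$[\pi_jX]_{i+N}$ takes $O(1)$ values. Moreover,
$[\pi_jX]_{i+N+n}=A_i+B_i+O(1)$. The chain rule therefore gives
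\begin{equation}\label{e:blocks}
 a_{L+N}(\pi_j)\ge\sum_i\bigl(H(A_i+B_i\mid\cG_i)-O(1)\bigr).
\end{equation}

\emph{Step 1: the $B_i$ have positive entropy.}
Conditioning further on $[Y]_{L+N}$ and using \eqref{e:U}, we have
\begin{equation}\label{e:B}
 \sum_iH(B_i\mid\cG_i)\ge H([Y]_L,[Z]_L\mid\nu)-a_{L+N}(U)-O(1)
 \ge3cL-o(L)\ge2cL.
\end{equation}

\emph{Step 2: $A_i$ and $B_i$ are nearly independent.}
By \eqref{e:U},
\[
 \sum_iH(A_i\mid\cG_i)\le\sum_iH(A_i\mid\nu,[Y]_{i+N})\le a_{L+N}(U)\le bL+o(L).
\]
For the opposite estimate, let $l<L$ be a multiple of $N$. If $l\le i<l+N$,
then $[Z]_{l+N}$ determines $B_i$. Hence
\[
 \sum_{l\le i<l+N}H(A_i\mid\cG_i,B_i)
 \ge H_{l+2N}\bigl(Y\mid\nu,[Y]_{l+N},[Z]_{l+N},\omega|(l+N)\bigr)
 \ge a_N(\pi)-O(1).
\]
Here we used \eqref{e:stat}, the bound $\|U-\pi\|\le2^{-N}$, and the fact that
$\omega|(l+N)$ leaves $O(1)$ possibilities for $[Y]_{l+N}$ and $[Z]_{l+N}$.
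Summing over $l$ and subtracting,
\[
 \frac nL\sum_iI(A_i;B_i\mid\cG_i)
 \le n\Bigl(b-\frac{a_N(\pi)-O(1)}N\Bigr)+o_{L\to\infty}(1).
\]
With $n$ fixed, our choice of parameters makes this arbitrarily small.

From now on let $i$ be uniformly random and independent of $(\nu,\omega)$. Let
$Z'$ have the same conditional law as $Z$ given $(i,\cG_i)$, and be
conditionally independent of $\omega$. By Pinsker's inequality and uniform
continuity of entropy on alphabets of size $4^{dn}$,
\begin{equation}\label{e:indep}
 H(A_i+B_i\mid i,\cG_i)\ge H(A_i+[Z']_{i+n}\mid i,\cG_i)-1.
\end{equation}

\emph{Step 3: applying Lemma~\ref{l:growth}.}
Let $\cG$ be generated by $i$, $\cG_i$ and $\omega|(i+N)$, and set
\[
 (\nu',\omega')=\Phi^{i+N}(\nu,\omega),\qquad
 Z''=2^i\bigl(Z'-\E(Z'\mid\cG)\bigr).
\]
The pair $(\nu',\omega')$ has law $P$. Given $i$, $\nu$ and $\omega|(i+N)$, the
law of $\omega'$ is $\nu'$, and the remaining generators of $\cG$ take $O(1)$
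values. So $I(\omega';\cG\mid\nu')=O(1)$. The vector $Z''$ lies in $W^\perp$,
has length at most $\sqrt d$, and is independent of $\omega'$ given $\cG$. By
\eqref{e:B}, $H_n(Z''\mid\cG)\ge2cn-O(1)\ge cn$. Since $\|U-\pi\|\le2^{-n}$,
Lemma~\ref{l:growth} gives
\[
 H(A_i+[Z']_{i+n}\mid\cG)\ge H_n(\pi X(\omega')+Z''\mid\cG)-O(1)
 \ge(b+\delta)n-O(1).
\]
Combine this with \eqref{e:blocks} and \eqref{e:indep}, and let $L\to\infty$.
We obtain $\beta(V_j)\ge b+\delta-O(1/n)\ge b+\delta/2$ for all large $j$, a
contradiction.
\end{proof}

For $F\in G(d,k)$, we call $\{V\in G(d,d-k):V\cap F\ne\{0\}\}$ a \emph{Schubert
hypersurface}. It is the zero set of a linear function of the Pl\"ucker
coordinates of $V$.
\begin{corollary}\label{c:ergodic}
Let $P\in\CP$ be ergodic. Suppose that $V_j\to V$ in $G(d,d-k)$ and
$\beta(V_j)\to\beta(V)<\min\{k,\alpha(P)\}$. Then some Schubert hypersurface
contains $V_j$ for infinitely many $j$.
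\end{corollary}
\begin{proof}
Let $b=\beta(V)$. Consider all ways to pass to a subsequence and choose
subspaces $V_j'\subset V_j$ of a common dimension with $\beta(V'_j)\to b$. Take
one for which this dimension is minimal. We may assume $V_j'\to V'\subset V$.
By monotonicity and lower semicontinuity, $\beta(V')=b$. In particular
$V'\ne\{0\}$, since $b<\alpha(P)$.

Apply Proposition~\ref{p:perturb} to $V'$. It gives $W\supset V'$ with
$\beta(V'_j\cap W)\to b$, so minimality forces $V_j'\subset W$ for large $j$. By
\eqref{e:sat}, the codimension $r$ of $V'_j$ in $W$ satisfies $r\le b<k$. Also
$r<\dim W$. Choose a subspace of $W$ of dimension $r+1$ and enlarge it to a
$k$-plane $F$. Then $F$ meets $V_j'$ non-trivially for all large $j$.
\end{proof}

\subsection{Covering the exceptional subspaces}
We now remove the assumption of ergodicity and make the planes depend
measurably on $P$.
\begin{proposition}\label{p:cover}
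There are Borel maps $F_n\colon\CP\to G(d,k)$, $n\in\N$, such that if
$V\in G(d,d-k)$ and $V\cap F_n(P)=\{0\}$ for all $n$, then
\begin{equation}\label{e:generic}
 \Delta_P(V)\le\int\max\{0,\alpha(Q)-k\}\,d\Xi_P(Q).
\end{equation}
\end{proposition}
\begin{proof}
Fix a countable base of open sets $\mathcal U$ for $G(d,d-k)$, and put
\[
 \mathcal E(P,\mathcal U,q)=\{V'\in\mathcal U:\Delta_P(V')\ge q\}.
\]
Suppose that \eqref{e:generic} fails for $P$ and $V$. We claim that, for some
$\mathcal U\ni V$ and rational $q<\Delta_P(V)$, finitely many Schubert
hypersurfaces cover $\mathcal E(P,\mathcal U,q)$.

If not, we can choose $V_j\to V$ with $\liminf_j\Delta_P(V_j)\ge\Delta_P(V)$
while avoiding any finitely many hypersurfaces at each step. For each subfamily
of $V_1,\dots,V_{j-1}$ which lies in a Schubert hypersurface, fix one such
hypersurface, and choose $V_j$ outside all of them. Then any terms which lie in
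a common Schubert hypersurface have linearly independent Pl\"ucker vectors. So
no hypersurface contains more than $\binom dk$ terms.

Let $u_j(Q)=\beta_Q(V_j)-\beta_Q(V)$. These functions are uniformly bounded,
their negative parts tend to $0$ pointwise, and
$\limsup_j\int u_j\,d\Xi_P\le0$. Hence $u_j\to0$ in $L^1(\Xi_P)$, and almost
everywhere along a subsequence. Since \eqref{e:generic} fails,
$\beta_Q(V)<\min\{k,\alpha(Q)\}$ for a set of $Q$ of positive measure.
Corollary~\ref{c:ergodic} now gives a contradiction, which proves the claim.

For each $\mathcal U$, rational $q$ and $r\in\N$, let $\mathcal R$ be the set
of $(P,F^1,\dots,F^r)\in\CP\times G(d,k)^r$ such that every member of
$\mathcal E(P,\mathcal U,q)$ meets some $F^l$ non-trivially. Its sections are
compact. Its complement is the projection of
\[
 \{(P,F^1,\dots,F^r,V'):V'\in\mathcal U,\ \Delta_P(V')\ge q,\
 V'\cap F^l=\{0\}\text{ for all }l\}.
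\]
This is the intersection of an open and a closed subset of a compact metric
space, so it is $\sigma$-compact. Thus $\mathcal R$ is Borel, and the selection
theorem gives $r$ Borel maps $\CP\to G(d,k)$. Let $(F_n)$ enumerate these maps
over all $(\mathcal U,q,r)$. By the claim, every $V$ which violates
\eqref{e:generic} meets some $F_n(P)$ non-trivially.
\end{proof}

\section{Tangent fields}\label{s:fields}
It remains to assemble the fields and to show that the bounds are optimal.

\subsection{Constructing the fields}
We may define the fields separately on each integer translate of $[0,1)^d$. So
we assume that $K\subset[0,1)^d$, and take $P_x$ from Corollary~\ref{c:choice}.
\begin{proof}[Proof of Theorem~\ref{it:field}]
Set $\tau_n(x)=F_n(P_x)$ and $s=\max\{k,\dimA K\}$. If $0\le\alpha\le s$, then
$\max\{0,\alpha-k\}\le(1-k/s)\alpha$. Hence, if $x\in K$ and
$V\pitchfork\tau(x)$, Proposition~\ref{p:cover} and Corollary~\ref{c:choice}
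give
\[
 \Delta_{P_x}(V)\le(1-k/s)\alpha(P_x)\le\gamma_k(K).
\]
Part (ii) now follows from Proposition~\ref{p:slice}. Part (i) follows from
(ii), since $M$ is locally a level set of a $C^1$ submersion to $\R^k$.
\end{proof}

For Theorem~\ref{it:single} we do not need \S\ref{s:exceptional}. We use a
critical subspace instead, as in the theory of Brascamp--Lieb inequalities
\cite{BCCT}.
\begin{proof}[Proof of Theorem~\ref{it:single}]
For $P\in\CP$, set $\psi_P(V)=\Delta_P(V)-\alpha(P)\dim V/d$. This function
vanishes at $\{0\}$ and at $\R^d$. By upper semicontinuity it attains its
maximum over all subspaces at some $W$. Choose $F\in G(d,k)$ with $F\subset W$
or $F\supset W$. If $V\in G(d,d-k)$ and $V\cap F=\{0\}$, then $V+W=\R^d$ or
$V\cap W=\{0\}$. In both cases Lemma~\ref{l:beta}(iii) gives
\[
 \psi_P(V)+\psi_P(W)\le\psi_P(V\cap W)+\psi_P(V+W)\le\psi_P(W).
\]
Thus $\psi_P(V)\le0$ for every $V$ complementary to $F$.

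The pairs $(P,F)$ with this last property form a set with compact sections. Its
complement is the projection of the $\sigma$-compact set of triples $(P,F,V)$
with $V\cap F=\{0\}$ and $\psi_P(V)>0$. So we can choose $F=F(P)$ in a Borel
way. Set $\tau(x)=F(P_x)$, and apply Proposition~\ref{p:slice} as before,
using $\alpha(P_x)\le\dimH K$.
\end{proof}

\subsection{Sets with large slices}\label{ss:sharp}
The bound $\gamma_k(K)$ is trivially optimal when it is zero. For the remaining
cases we use products of uniformly branching sets of the kind considered in
\cite{BOR}. The case $s=d$ shows that Theorem~\ref{it:single} is optimal.
\begin{proposition}
Let $k<s\le d$ and $0<t\le s$. There is a compact set $K\subset\R^d$ with
$\dimA K=s$ and $\dimH K=t$ such that, for every countable field of $k$-planes
$\tau$, some $C^1$ submanifold $M$ of codimension $k$ satisfies
\[
 \dimH\{z\in K\cap M:T_zM\pitchfork\tau(z)\}\ge(1-k/s)t.
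\]
\end{proposition}
\begin{proof}
Let $\theta=t/s$. Choose $D\subset\N$ with
$\#(D\cap J)=\frac{s-k}{d-k}\#J+O(1)$ for every finite interval $J\subset\N$.
For $j\ge j_0$, where $j_0$ is large, put $l_j=j^2$,
$m_j=j^2+\lfloor2\theta j\rfloor$, $g_j=\lfloor\sqrt j\rfloor$ and
\[
 I_j=\N\cap(l_j,m_j],\qquad I'_j=D\cap(l_j+g_j,m_j-g_j].
\]
Let $A\subset\R^{d-k}$ consist of the points whose binary digits are free at the
positions in $\bigcup_jI_j'$ and zero elsewhere. Define $B\subset\R^k$ in the
same way using $\bigcup_jI_j$. Let $\lambda_A$ and $\lambda_B$ be the measures
under which the free digits are independent and uniform, and set
$K=A\times B$.

The set $\bigcup_jI_j$ has density $\theta$, and $\bigcup_jI'_j$ has density
$\theta(s-k)/(d-k)$. So $\dimH K=\theta s=t$, and every set of positive
$\lambda_A$-measure has dimension at least $\theta(s-k)=(1-k/s)t$. Any $n$
consecutive positions carry at most $sn+O(1)$ free binary digits, and this is
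attained in the middle of long blocks. So $\dimA K=s$.

Given $\tau$, use Fubini's theorem to choose a linear map
$L\colon\R^{d-k}\to\R^k$ with $\|L\|\le1$ whose graph $V$ satisfies
$V\pitchfork\tau(z)$ for $(\lambda_A\times\lambda_B)$-almost every $z$. Write
$x=\sum_jx_j\in A$ and $y=\sum_jy_j\in B$ according to the blocks, and define
\[
 h(x)=\sum_jh_j(x),\qquad h_j(x)=2^{-m_j}[Lx_j]_{m_j}.
\]
If $x,x'\in A$ first differ in block $j$, then $|x-x'|\ge2^{-m_j+g_j-1}$, while
$|h(x)-h(x')-L(x-x')|=O(2^{-m_j})$. By Whitney's extension theorem, $h$ extends
to a $C^1$ map on $\R^{d-k}$ with derivative $L$ on $A$.

The $y_j$ are independent, and $y_j$ is uniform on
$2^{-m_j}\Z^k\cap[0,2^{-l_j})^k$. We have $|h_j(x)|\le2d\,2^{-l_j-g_j}$. Let
$B_0$ be the set of $y\in B$ such that, for every $j$, the distance from $y_j$
to the boundary of $[0,2^{-l_j})^k$ exceeds this bound. Then
$\lambda_B(B_0)\ge1-O(\sum_{j\ge j_0}2^{-g_j})>0$. For each $x\in A$,
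translation by $h(x)$ agrees on $B_0$ with a cyclic translation in each block.
It therefore maps $B_0$ into $B$ and preserves $\lambda_B$ there.

Consequently, there is a $y\in B_0$ such that $V\pitchfork\tau(x,y+h(x))$ for
$\lambda_A$-almost every $x$. The graph $M$ of $y+h$ has the required property.
\end{proof}

\begin{remark}
The field in Theorem~\ref{it:field} cannot be taken constant, as one sees by
letting $K=M$ be a circle. Nor can it be taken finite. Let $C\subset[0,1]$ be
the set of numbers with base $4$ digits in $\{0,1\}$ and let $K=C\times C$, so
$\dimH K=\dimA K=1$. For each $n\in\N$, the image of $K$ under
$f_n(x,y)=x+4^{-n}y$ has packing dimension at most $\log3/\log4$. By
Theorem~\ref{it:field}(ii), outside a set of dimension at most $\log3/\log4$,
the field contains all the lines $\ker f_n$ at each point of $K$.
\end{remark}

\begin{remark}
Finally, we recover Proposition~\ref{p:wu} for compact $K$. Let $s=\dimA K$. By
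\cite{F08,KOR}, there is a microset $K'$ with $\dimA K'=s$ and
$\mathcal H^s(K')>0$. Let $\lambda$ be an $s$-Frostman measure on $K'$, and let
$\tau$ be the field of $K'$. The law of each $\tau_n$ under $\lambda$ has
countably many atoms. For every other line $V$, Theorem~\ref{it:field}(ii)
applies to $\pi_V$ on a set of full $\lambda$-measure. Hence
$\dimA\pi_V(K)\ge\dimP\pi_V(K')\ge\min\{1,s\}$.
\end{remark}

\end{document}
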